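\documentclass[prl,aps,twocolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cL}{{\cal L}}
\newcommand{\cC}{{\cal C}}
\newcommand{\dc}[1]{\|#1\|_{\rm dc}}

\begin{document}
\title{Low-temperature dc conductance of a quantum wire with a barrier of arbitrary height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Transport of a spinless Luttinger liquid through a barrier is studied at finite bandwidth, without any expansion in the barrier height. For every repulsive interaction $g<1$ and every barrier height, we prove that the linear dc conductance vanishes at least as fast as $T^{2/g-2-\epsilon}$, for any $\epsilon>0$. This excludes a $T^2$ term for $g<1/2$ throughout the crossover from weak to strong barriers. The proof rests on an exact real-time decomposition of the current, which bounds the dc conductance by the imaginary-time probability of a phase slip.
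\end{abstract}
\maketitle

A single barrier is expected to turn a one-dimensional wire of repulsively interacting electrons into an insulator at low temperature \cite{kf}. The underlying model also describes tunneling between quantum Hall edges and the resistively shunted Josephson junction \cite{schmid}. In this Letter, we prove an upper bound on its dc conductance which has the predicted exponent and holds for any barrier height.

The available exact solutions \cite{fls,blz} apply in the scaling limit, where the barrier $V_0$ is negligible compared to the bandwidth $\omega_c$. Expansions about the insulating fixed point \cite{ir} assume that this fixed point is reached. For intermediate barriers, the evidence has been numerical. Moon {\em et al.} \cite{moon} continued imaginary-time data to real time, while Leung, Egger, and Mak (LEM) \cite{lem} simulated the real-time dynamics at two barrier heights for each of $g=1/3$ and $2/3$. Later imaginary-time simulations have mapped the crossover very accurately \cite{mc}. The rigorous results known to us concern static properties of related inverse-square chains \cite{fz,bh}.

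The dc limit poses a difficulty of its own. At $T>0$ it lies below the first Matsubara frequency, and a narrow peak in ${\rm Re}\,G(\omega)$ can dominate it while leaving almost no trace in imaginary time or at short real times. Our method removes this difficulty without any assumption on relaxation rates.

For interaction parameter $g<1$, Kane and Fisher (KF) \cite{kf} predicted $G\sim T^{2/g-2}$. Guinea {\em et al.} \cite{guinea} argued that small charge fluctuations add a second term at finite bandwidth,
\begin{equation}
G=c_1T^2+c_2T^{2/g-2}, \label{guin}
\end{equation}
which would dominate for $g<1/2$. The data of LEM indicated $c_1=0$. Our result is the following. {\em For every $0<g<1$, $V_0>0$, $0<\omega_c<\infty$ and $\epsilon>0$, the dc conductance (\ref{kubo}) of the model (\ref{model}) obeys}
\begin{equation}
G(T)\le (e^2/h)\,(T/\omega_c)^{2/g-2-\epsilon} \label{main}
\end{equation}
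{\em at all sufficiently low temperatures.}

Only the even part $\phi$ of the phase field feels the barrier. With $\hbar$, $k_B$ and the velocity set to one, its Lagrangian is
\begin{equation}
\frac{\eta}{2}\int_0^L\! dx\,(\dot\phi^2-\phi'^2)
+\frac{\eta}{2\omega_c}\dot\theta^2+V_0\cos\theta . \label{model}
\end{equation}
Here $\eta=1/2\pi g$, $\theta(t)=\phi(0,t)$ and $\phi(L,t)=0$. The second term supplies the bandwidth cutoff. The current is $e\dot\theta/2\pi$, so that
\begin{equation}
G=\frac{e^2}{4\pi^2}\varlimsup_{\lambda\to0}\varlimsup_{L\to\infty}
\lambda\!\int_0^\infty\!\! dt\,e^{-\lambda t}\,i\av{[\theta(t),\theta(0)]}. \label{kubo}
\end{equation}
If the linear response to a voltage step reaches a long-time plateau, (\ref{kubo}) is the plateau value.

From now on $\omega_c=1$, $\beta=1/T$ and $\delta=T^{2/g-2}$. We write $A\preceq B$ if $A\le\beta^{o(1)}B$ as $\beta\to\infty$, with $L\to\infty$ taken first. Divide the imaginary-time circle into $p$ equal {\em blocks}, where $p$ is the power of two with $\ln^2\beta\le p<2\ln^2\beta$. Let $P_{\rm slip}$ be the probability that the $p$ block averages of $\theta(\tau)$ are not all within $1/4$ of the same multiple of $2\pi$. The first major step of the proof is the static estimate
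\begin{equation}
P_{\rm slip}\preceq\delta . \label{slip}
\end{equation}
The second step converts it into $G\preceq\delta$, which is (\ref{main}).

We begin with standard correlation inequalities \cite{gin}. The path $\theta(\tau)$ has a Gaussian weight with kernel $\eta(|\omega|\coth|\omega|L+\omega^2)$, multiplied by $\exp(V_0\int\cos\theta)$. Write $\theta(h)=\int h\theta$. Reweight a centered Gaussian measure by $\exp\sum J_a\cos\theta(h_a)$, and a primed copy by $\exp\sum J'_a\cos[\theta(h_a)-y_a]$, where $0\le J_a'\le J_a$. Then
\begin{equation}
\av{\cos\theta(h)}\ge\av{\cos[\theta(h)-y]}' . \label{gin}
\end{equation}
Indeed, in the independent, identically distributed variables $(\theta'\pm\theta)/2$, the difference expands into a sum of squares. Quadratic terms are limits of cosines, and a uniform zero mode is a limit of wide Gaussians. Raising the barrier or the Gaussian action, even locally, therefore increases $\av{\cos\theta(h)}\ge0$. It decreases $\av{\theta(h)^2}$ and also the ratio
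\begin{equation}
\Big\langle\prod_a w[\theta(h_a)-y_a]\Big\rangle\Big/
\Big\langle\prod_a w[\theta(h_a)]\Big\rangle , \label{ratio}
\end{equation}
where each $w(x)$ is $e^{J(\cos x-1)}$ or $e^{-Jx^2}$. Finally, shifting the argument of the cosine only adds phases to the positive Coulomb gas expansion. Completing the square thus gives
\begin{equation}
\av{e^{\theta(h)}}\le \exp\big[\tfrac12\av{\theta(h)^2}_{V_0=0}\big]. \label{gauss}
\end{equation}

The kernel $|\omega|$ represents the Dirichlet energy of the harmonic extension of $\theta$ into the wire. This energy only decreases when we cut along lines of constant $\tau$. Disjoint arcs then become independent {\em segments}. For a segment of length $r$, rescaled to $0<u<\pi$, we have $\theta=\sum_{n\ge0}\theta_n\cos nu$, with $\theta_0$ taken modulo $2\pi$. The action is
\begin{equation}
\frac{E}{8g}+\frac{\mu}{r}\int\theta'^2-\nu r\int\cos\theta,
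\qquad E=\sum n\theta_n^2 , \label{seg}
\end{equation}
with constants $\mu,\nu>0$. We need the expected fact that long segments are pinned:
\begin{equation}
\av{\cos\theta_0}\to1,\quad \av{\theta_n^2}\to0\ \ (n\ge1)
\quad\text{as } r\to\infty . \label{pin}
\end{equation}

To prove it, we first show that $A=\av{\cos\theta_0}$ has $\varliminf A\ge A_0(g)>0$, independently of $\mu$ and $\nu$. We use a fractional moment, as in the theory of multiplicative chaos \cite{kp}. Expanding in $\nu$ gives a gas of unit charges $q$ with weight $W(q)=z^{|q|}e^{-(q,cq)/2}$, where $z=\nu r/2$. On $I=[\pi/4,3\pi/4]$ the interaction is $c(u,u')=-2g\ln(|u-u'|+d_0)+O(1)$, with $d_0\propto1/r$. If $Z_k$ is the partition function at total charge $k$, then $A=Z_1/Z_0$. Completing the square shows that, at any total charge,
\begin{equation}
\sum_q W(q)\,e^{(h,cq)}\le Z_0\,e^{(h,ch)/2}. \label{gas}
\end{equation}

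Add to the neutral gas a positive charge at a uniform point $u\in I$. Relative to the gas of charge one, the resulting law has density $A\Sigma$. Here $\Sigma(q')=|I|^{-1}\sum_xW(q'-x)/W(q')$, summed over the positive charges in $I$. Jensen's inequality gives $A^\epsilon\av{\Sigma^\epsilon}\ge1$, and we fix $0<\epsilon<1-g$. By (\ref{gas}), the term $x=u$ has $\epsilon$th moment $O(r^{-\epsilon+g\epsilon(1+\epsilon)})$, which tends to zero.

Group the other terms into dyadic shells $\Sigma_d$, with $|x-u|+d_0$ of order $d$. Let $h$ be the uniform unit charge on $I\cap[u-d,u+d]$. H\"older's inequality and (\ref{gas}) give
\begin{align*}
\av{\Sigma_d^\epsilon}&\le\av{\Sigma_d\,e^{-(h,cq)}}^\epsilon\,
\av{e^{\epsilon(h,cq)/(1-\epsilon)}}^{1-\epsilon}\\
&\le C\,d^{\epsilon(1-g)}\,d^{-g\epsilon^2/(1-\epsilon)} .
\end{align*}
The total exponent is positive, so the shells are summable. This proves the bound on $A$.

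Next we treat the modes $n\ge1$. By monotonicity, we may move $g$ as close to $1$ as we like and lower $\mu$ and $\nu$. By (\ref{gauss}), any sequence $r\to\infty$ has a subsequence on which the law with parameters $2^{-k}(\mu,\nu)$ converges for every $k$. These limits are monotone in $k$, and we work in their limit as $k\to\infty$.

This limiting law has the reparametrization invariance familiar from critical dissipative systems \cite{ct}. Let $\psi$ be a diffeomorphism of $[0,\pi]$ near the identity, which extends to a smooth odd map of the circle. The substitution $\theta\to\theta\circ\psi$ multiplies the two integrands in (\ref{seg}) by factors between $1/2$ and $2$. This places the model between $k-1$ and $k+1$, and has no effect in the limit. It also changes $E$ by a quadratic form $Q$. Writing $E$ as a double integral with kernel $\sin^{-2}[(u-u')/2]$ shows that $Q$ has a small smooth kernel, so $e^{-Q/8g}$ is uniformly integrable by (\ref{gauss}). Hence, for any observable $O$,
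\begin{equation}
\av{O(\theta\circ\psi)\,e^{-Q/8g}}=\av{O}\av{e^{-Q/8g}}. \label{rep}
\end{equation}

Introduce $X(\zeta)=\sum_{n\ge0}\theta_n\tanh^n(\zeta/2)$. Its real part at $\zeta=s+i\pi/2$ is $\theta(u)$, with $\cos u=\tanh s$. Translations and reflections of $s$ preserve $E$ and are therefore symmetries. In particular, $m=\av{X'(y)^2}/g\in[0,1]$ is the same for all real $y$. The vector field $\tanh(s-y)\partial_s$ produces the variations
\[
{\cal D}_yX(\zeta)=\frac{\cosh(\zeta-y)X'(\zeta)-X'(y)}{\sinh(\zeta-y)}
\]
and ${\cal D}_yE=2X'(y)^2$. The first expression is analytic, is real on the real axis, and has the required real part on the boundary. The second follows from the mode expansion at $y=0$, where the vector field is $-\frac12\sin2u\,\partial_u$. Differentiating (\ref{rep}) gives
\begin{equation}
\av{{\cal D}_yO}=\tfrac14\av{[X'(y)^2/g-m]\,O}. \label{ward}
\end{equation}

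Take $O=e^{i\alpha X(y)+i\kappa X(y+s)}$ with $\alpha+\kappa$ an integer. Put $\Gamma(s)=\av{O}$, $\Xi(s)=\av{i\alpha X''(y)O}$ and $\gamma=\kappa/\alpha$. Then $\Gamma''=\Xi-\alpha^2\av{X'(y)^2O}$, and (\ref{ward}) reads
\begin{equation}
\Xi-\frac{\av{X'(y)^2O}}{4g}+\frac{m\Gamma}{4}
+\frac{\cosh s+\gamma}{\sinh s}\,\Gamma'=0 . \label{w0}
\end{equation}
We use this identity twice.

First let $\kappa=-\alpha$, with $0<4g\kappa^2\le1$. Monotonicity gives $\av{X'(y)^2O}\le gm\Gamma$, so that
\[
\Gamma''+\tanh(s/2)\,\Gamma'+g\kappa^2m\,\Gamma\le0 .
\]
Since $\Gamma\ge0$, and $\Gamma$ and $\Gamma'$ are bounded, $m>0$ implies $\int_0^\infty\Gamma<\infty$. The average of $e^{i\kappa[X(s)-X(0)]}$ over $0<s<S$ then vanishes in mean square as $S\to\infty$.

Second, let $\alpha=g^{-1/2}$ and $\kappa=1-\alpha$, so that $\gamma=\sqrt g-1$ and $\Gamma(0)\ge A_0$. This choice makes $e^{i\alpha X}$ a degenerate field \cite{bpz}. Equation (\ref{w0}) and the $y$ derivative of (\ref{ward}) at fixed $O$ form the closed system
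\begin{align}
3\Xi+\Gamma''+m\Gamma&=-4\,\frac{\cosh s+\gamma}{\sinh s}\,\Gamma',\nonumber\\
\Xi'+\frac{2\gamma\,\Xi}{\sinh s}&=\Big[1+2\,\frac{1+\gamma\cosh s}{\sinh^2s}\Big]\Gamma' . \label{ode}
\end{align}
The vector ${\bf v}=(\Gamma'/\sinh s,\ \Xi+m\Gamma/3)$ is bounded at $s=0$. It obeys $\sinh s\;{\bf v}'=M(s){\bf v}+(0,2\gamma m\Gamma/3)$, where $M(0)$ has eigenvalues $-2$ and $-3$ at $\gamma=0$. For small $\gamma$, it follows that $|{\bf v}|\le C|\gamma|\sup|\Gamma|$ on $(0,1]$.

For $s\ge1$, the vector $(\Gamma',\ \Xi+m\Gamma/3)$ obeys a linear system with source $O(\gamma e^{-s})\Gamma$. Its matrix is within $O(e^{-s})$ of a constant matrix with eigenvalues $-2\pm\sqrt{1-m}$. Thus $|\Gamma'|\le C|\gamma|e^{-s/2}\sup|\Gamma|$, uniformly in $m$. For $g$ close to $1$ we conclude that $\Gamma(s)\ge A_0/2$ for all $s$. But now $O=e^{iX(y)}e^{i\kappa[X(y+s)-X(y)]}$ with small $\kappa\ne0$, so this contradicts the first case unless $m=0$. Hence $\av{\theta_n^2}\to0$ for $n\ge1$.

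For the zero mode, cut the segment into $k$ equal pieces. Their averages all approach $\theta_0$. Apply (\ref{ratio}) with $w(x)=e^{\cos x-1}$. All Fourier coefficients are nonnegative, so the bound on $A$ makes the ratio for one piece at most $e^{-c(1-\cos y)}$, with $c>0$. Any limit law of $\theta_0$ thus has $\av{w(\theta_0-y)^k}\le e^{-ck(1-\cos y)}$ for all $k$. No $y\neq0$ can lie in its support, and (\ref{pin}) follows.

Pinning also gives a joint estimate. Take $i$ disjoint arcs of length at least $r_0$. On each, take two averages of $\theta$, with weights bounded by a fixed constant divided by the length. Call the arc {\em bad} if these are not within a fixed $\epsilon$ of a common multiple of $2\pi$. Then
\begin{equation}
P(\text{all $i$ arcs are bad})\le[o(1)]^i\qquad(r_0\to\infty). \label{joint}
\end{equation}
Indeed, on a bad arc either the first average (modulo $2\pi$) or the difference of the two exceeds $\epsilon/2$ in size. Call this variable $Y$. In a segment, $Y\to0$ by (\ref{pin}), uniformly in the weights, since (\ref{gauss}) controls the high modes. Add to each $Y$ an independent noise $Y'$ with density proportional to $w$. By (\ref{ratio}), the joint density of the sums is at most the product of their segment densities, each divided by $\av{w(Y)}_{\rm seg}$. Each arc and choice of $Y$ therefore contributes at most $2P_{\rm seg}(|Y+Y'|>\epsilon/4)/\av{w(Y)}_{\rm seg}$. This is as small as we please if we take first $J$ and then $r_0$ large.

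We now prove (\ref{slip}) by weighing the Gaussian cost of a slip against the number of its positions. A related comparison for Ising interfaces appears in Ref.~\cite{bh}. Fix a small $\epsilon$ and subdivide the circle dyadically. Arcs of generation $j$ have length $r_j=2^jr_0$, with $\beta^\epsilon\le r_0<2\beta^\epsilon$, and the blocks form generation $n$. For a point $x$ of the finest grid, put
\[
\theta_j^\pm=\frac1{\ln2}\int_{r_j}^{2r_j}\frac{ds}{s}\,\theta(x\pm s).
\]

Call scale $j$ {\em spiked} if the average over some generation-$j$ arc meeting $[x-r_j,x+r_j]$ differs from $\theta_j^+$ by more than $\Lambda$. The free covariance of two such differences is $O(2^{-|j-j'|/2})$. By (\ref{gauss}), $i$ given scales are all spiked with probability at most $(Ce^{-\Lambda^2/C})^i$. There are at most $2\beta^2$ choices of $x$ and of a set of scales. We can thus fix $\Lambda$ so that, except with probability $\delta$, no $x$ has more than $\epsilon n$ spiked scales.

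Next fix $k\ge3$ with $2^{2-k}(\Lambda+\epsilon)\le1/8$. Call scale $j\ge k$ {\em smooth} if, on each side, $\theta_j^\pm$ and the averages over all generation-$(j-k)$ arcs in $x\pm[r_j/2,4r_j]$ lie within $\epsilon$ of one multiple $2\pi N_j^\pm$. Consecutive smooth scales have the same integers $N^\pm$. The side arcs of every third scale are disjoint, so (\ref{joint}) applies. Except with probability $\delta$, no $x$ has more than $\epsilon n/(k+1)$ scales that are not smooth. We discard both exceptional events.

Call two adjacent arcs of one generation an {\em active pair} if their averages are not within $1/4$ of a common multiple of $2\pi$. One of the three pairs formed by their four halves is then also active. The event in (\ref{slip}) thus yields a nested chain of active pairs, which ends at a grid point $x$.

Suppose that scales $j-k,\ldots,j$ are smooth at $x$, and that $j-k$ is not spiked. Then $N_j^+\ne N_j^-$. Otherwise all but four of the generation-$(j-k)$ arcs in the $j$th pair would have averages within $\epsilon$ of $2\pi N_j^+$, and those four within $\Lambda+\epsilon$. The pair would not be active. Hence $\theta$ jumps across $x$ at all but $3\epsilon n$ scales of the chain.

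Periodicity forces a second chain. Pick a jump scale $j_1\ge(1-3\epsilon)n$, and go from $x+2r_{j_1}$ to $x-2r_{j_1}$ the long way around the circle. We must meet an active pair of generation $j_1-k$, whose chain ends at some $x'$ with $|x-x'|\ge2r_{j_1}$. Together, $x$ and $x'$ have $i\ge2(1-7\epsilon)n$ jump scales $j\le j_1-k$. Summing over these with the signs of the jumps gives
\[
Y=\ln2\sum\pm(\theta_j^+-\theta_j^-)\ge2(\pi-\epsilon)\,i\ln2 .
\]

Each point contributes $\int du\,\sigma(u)[\theta(x+e^u)-\theta(x-e^u)]$ to $Y$, with $\sigma=0,\pm1$. For the covariance $-2g\ln|\tau-\tau'|$, this has variance
\[
4g\!\iint\! du\,du'\,\sigma(u)\sigma(u')\ln\coth\frac{|u-u'|}{2}
\le2\pi^2g\!\int\!\sigma^2 ,
\]
because the positive kernel has integral $\pi^2/2$. The dipole moments are $O(|x-x'|)$, so the cross term and the correction from periodicity are $O(1)$. By (\ref{gauss}), a given pattern of jumps has probability at most $C\,2^{-i(1-\epsilon/\pi)^2/g}$. There are at most $\beta^2$ pairs $x,x'$. The sign is constant along each run of jump scales, so the number of patterns is $\beta^{O(\epsilon|\ln\epsilon|)}$. Since $2^n=\beta^{1-\epsilon-o(1)}$ and $\epsilon$ is arbitrary, (\ref{slip}) follows.

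We turn to the second major step, the passage to real time. It is a quantum version of the decomposition of a reversible diffusion into forward and backward martingales \cite{lz}. We replace $\theta$ by a staircase function which is nearly constant in each well. This leaves the dc current unchanged. We then split the resulting current into an incoming and an outgoing part, whose autocorrelations decay by causality alone.

Let $\rho$ be the Gibbs state, $\Omega=\rho^{1/2}$ and $\cL=[H,\cdot\,]$. Put $A^{(z)}=\rho^zA\rho^{-z}=e^{-z\beta\cL}A$ and $\|A\|_q=({\rm Tr}|A|^q)^{1/q}$. We call $A$ {\em tame} if
\[
\|A^{(z)}\rho^{1/q}\|_q\preceq1
\]
for each fixed $q$, uniformly for bounded ${\rm Re}\,z$. We call it {\em small} if also $\|A\Omega\|_2\preceq\delta^{1/2}$. By H\"older's inequality, products and adjoints of tame operators are tame. If $A$ is small, the three-lines theorem \cite{simon} between its $2$-norm and its tame $4$-norms gives
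\[
\|A^{(z)}\rho^{1/q}\|_q\preceq\delta^{(1-\epsilon)/2},\qquad 1/q=1/2-\epsilon/4,
\]
for every $\epsilon>0$. Hence $A^{(z)}$, $A^\dagger$, and the products of $A$ with tame operators on either side are small.

The incoming and outgoing currents
\[
j_{\rm in,out}(t)=\tfrac12(\dot\phi\pm\phi')(x,t\mp x)
\]
do not depend on $x$. They give $\dot\theta=j_{\rm in}+j_{\rm out}$ and $\theta=a+\bar a$, with
\[
a(t)=-\int_t^{t+L}j_{\rm in},\qquad \bar a(t)=\int_{t-L}^tj_{\rm out}.
\]
For $|t-s|<L$, the equal-time commutation relations in the wire imply
\begin{align}
[a(t),\theta(s)]&=0\qquad(t>s),\nonumber\\
[a(t),a(s)]&={\rm const}\times{\rm sgn}(t-s). \label{caus}
\end{align}
The same holds for $\bar a$ with time reversed.

For $q\ge2$ and large $L$, either smeared current satisfies
\begin{equation}
\|j(h)\rho^{1/q}\|_q^2\le Cq\int dt\,(T|h|^2+\beta|h'|^2). \label{mom}
\end{equation}
To see this for compactly supported $h$, translate $j(h)$ into the region $L/4<x<3L/4$. Given $\theta(\tau)$, the wire is Gaussian, with mean equal to the harmonic extension. In this region the nonzero modes of the extension are exponentially small in $L$, and the zero mode has slope $O(L^{-1/2})$. By (\ref{gauss}), $j(h)$ is sub-Gaussian with the free variance, up to an error which vanishes as $L\to\infty$. Then (\ref{mom}) follows from the Araki--Lieb--Thirring inequality $\|A\rho^{1/q}\|_q^q\le\av{|A|^q}$ for self-adjoint $A$ \cite{simon}. Functions with Gaussian tails are handled by summing over pieces. The same argument bounds the smeared $a$, $\bar a$ and $\theta$ by $\sqrt q$ times a power of $L$. Gaussian tails beyond $|t|=L/4$ may therefore be dropped below.

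Let $f$ be the normalized Gaussian of width $\ell=p^2\beta$, and put $b=\int dt\,f(t)\theta(t)=\hat f(\cL)\theta$. The operators $e^{isb}$ with $|s|\le p$ are uniformly tame. Indeed, (\ref{mom}) gives $\|(b^{(z)}-b)\rho^{1/q}\|_q\le C\sqrt q/p$ for bounded real $z$. Writing $M(s,z,q)=\|e^{isb^{(z)}}\rho^{1/q}\|_q$, Duhamel's formula yields, for $s>0$,
\[
M(s,z,q)\le1+\frac{C\sqrt{q_1}}{p}\int_0^s\!ds'\,M(s',z-1/q_1,q'),
\]
where $1/q'=1/q-1/q_1$. Iterate with $q_j=6qj^{3/2}$. The resulting series is bounded by $\sum_n(C\sqrt q)^n/n!^{1/4}$. The remainder tends to zero because, at fixed $L$, the exponential series bounds $M$.

Now define the staircase $F(x)=x+P(x)$, with $P$ periodic, by
\[
F'(x)=\sum_{|k|\le p}F_ke^{ikx}\propto\sin^{2p}(x/2),\qquad F_0=1 .
\]
Then $\sum|F_k|\le C\sqrt p$, and $F'\le C\sqrt p\,4^{-p}$ on $[-1,1]$. Its divided difference defines the tame operator
\begin{equation}
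B=\sum_kF_k\int_0^1ds\;e^{iskb}\,\big(e^{i(1-s)kb}\big)^{(1)} . \label{B}
\end{equation}
We show first that $G\preceq\delta$ if $B$ is small, and then that $B$ is small.

On Hilbert--Schmidt operators $\psi$, define
\[
\cC(A)\psi=A\psi-\psi A^{(1/2)} .
\]
For self-adjoint $A$, one has $\cC(A)^\dagger B\Omega=[A,B]\Omega$. Thus $\cC(A)$ is a thermal creation operator \cite{aw}. Define also the seminorm
\[
\dc{\psi}^2=\varlimsup_{\lambda\to0}\varlimsup_{L\to\infty}
\frac12\int dt\,e^{-\lambda|t|}\,(e^{it\cL}\psi,\psi).
\]
If $\nu$ is the spectral measure of $\cL$ in $\theta\Omega$, the expression under the limits in (\ref{kubo}) equals $\int d\nu\,\lambda\omega(1-e^{-\beta\omega})/(\lambda^2+\omega^2)$. By the sum rule $\int d\nu\,\omega(1-e^{-\beta\omega})=1/\eta$, only $\omega\to0$ contributes. Since $\cC(b)\Omega=(1-e^{-\beta\cL})\hat f(\cL)\theta\Omega$, we find $G=(e/2\pi)^2T\dc{\cC(b)\Omega}^2$.

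Acting on the integrand of $B\Omega$, the operator $ik\,\cC(b)$ is just $d/ds$. This gives the exact identity
\[
\cC(b)B\Omega=\cC(b)\Omega+(1-e^{-\beta\cL})P(b)\Omega .
\]
The last term has zero seminorm, because $P(b)$ is tame and the prefactor vanishes at zero frequency. With $a_t=\int du\,f(u-t)a(u)$, and likewise $\bar a_t$, we obtain
\begin{equation}
G\le\frac{e^2T}{4\pi^2}\Big(\dc{\cC(a_0)B\Omega}+\dc{\cC(\bar a_0)B\Omega}\Big)^2 . \label{lz}
\end{equation}

The two terms are estimated in the same way, so we treat the first. By (\ref{caus}), the commutator $[\cC(a_t)^\dagger,\cC(a_0)]$ tends to a number $c(t)$ as $L\to\infty$. This number is proportional to the change of ${\rm erf}(t/2\ell)$ under an imaginary shift of $t$ by $\beta$, so $\int|c|\,dt\le C\beta$. Commuting the two factors bounds the autocorrelation of $\cC(a_0)B\Omega$ by
\begin{equation}
|c(t)|\,\|B\Omega\|_2^2+\|[a_t,B]\Omega\|_2\,\|[a_{-t},B]\Omega\|_2 . \label{auto}
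\end{equation}

For $t\ge0$ and bounded real $z$, the commutator $[a_t,b^{(z)}]$ is $e^{-t^2/C\ell^2}$ times a tame operator. To verify this, cut both test functions smoothly into pieces of width $2\ell$, centered at $i\ell$ for $a$ and at $j\ell$ for $\theta$. By (\ref{caus}), only $i\le j+1$ contributes. In such a term we may subtract bumps of equal integral, at $(j+3)\ell$ for $a$ and at $(i-3)\ell$ for $\theta$, without changing the commutator. Both factors are then smeared currents. With $\rho^{1/2q}$ placed on each side, (\ref{mom}) bounds the term by $Cp^2(j-i+5)e^{-[(i-t/\ell)^2+j^2]/C}$. Summing over $i\le j+1$ proves the claim. Imaginary shifts of both test functions give the other tame norms.

Duhamel's formula now yields
\[
\|[a_t,B]\Omega\|_2\preceq e^{-t^2/C\ell^2}\qquad(t\ge0).
\]
For arbitrary $t$, write $a_t=a_{t_1}+(a_t-a_{t_1})$ with $t_1=\ell\ln\beta$. The first part contributes less than any power of $T$. By (\ref{mom}), the second is $1+|t|/\ell$ times a tame operator. If $B$ is small, therefore,
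\[
\|[a_t,B]\Omega\|_2\preceq(1+|t|/\ell)\,\delta^{1/2}.
\]
Use this bound for both factors in (\ref{auto}) when $|t|<t_1$, and the Gaussian bound for one factor otherwise. The integral of (\ref{auto}) over all times is then $\preceq\beta\delta$. The autocorrelation is bounded by its value at $t=0$, so the limit in $L$ may be taken inside the damped integral. Equation (\ref{lz}) gives $G\preceq\delta$.

It remains to deduce from (\ref{slip}) that $B$ is small. For a functional $X$ of the path on $j$ consecutive blocks, let $[X]$ be the operator $\rho^{j/p}$ with $X$ inserted into its path integral. For even $q\le p/j$, writing the trace as a path integral gives
\begin{equation}
\|[X]\rho^{1/q-j/p}\|_q\le\av{|X|^q}^{1/q}. \label{path}
\end{equation}
For a function $X$ of one block average $\theta_I$, define $\widetilde X$ by
\[
\widetilde X\rho^{1/p}=\frac{\hat f(\cL)}{\chi(\cL)}[X],\qquad
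\chi(\omega)=p\int_0^{1/p}\!ds\,e^{-s\beta\omega}.
\]
Then $\widetilde1=1$, $\widetilde{\theta_I}=b$, and complex conjugation of $X$ gives the adjoint. For bounded real $z$, the multiplier $e^{-z\beta\cL}\hat f/\chi$ is a superposition of real-time translations. Its kernel has $L^1$ norm tending to one, because $\ell\gg\beta$. Translations preserve all norms, so
\begin{equation}
\|\widetilde X^{(z)}\rho^{1/q}\|_q\le2\av{|X|^q}^{1/q}\quad(q\le p\ \text{even}). \label{til}
\end{equation}

Let $N$ be the integer nearest to $\theta_I/2\pi$. Let $\xi=\widetilde X$, where $X=\theta_I-2\pi N$ if this is at most $1/4$ in size, and $X=0$ otherwise. By (\ref{slip}) and (\ref{til}), $b-\xi-2\pi\widetilde N$ is small. We make $\xi$ bounded and self-adjoint by projecting onto energies below an arbitrarily high cutoff. This increases none of its norms and causes an arbitrarily small error at fixed $\beta$ and $L$. H\"older's inequality and (\ref{til}) with $q=p$ give
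\begin{equation}
{\rm Tr}\,\rho\,\xi^p\le2^{-p}. \label{xi}
\end{equation}

The operator $\widetilde N$ is almost conserved. For three consecutive blocks, the definitions give
\[
\widetilde N^{(z)}\rho^{3/p}-[N_2]=
\frac{e^{(1/p-z)\beta\cL}\hat f/\chi-1}{2\sinh(\beta\cL/p)}\,[N_1-N_3].
\]
The multiplier is smooth and rapidly decaying, and its kernel has $L^1$ norm $\preceq(1+|z|)^2$ for bounded ${\rm Re}\,z$. Moreover, $\av{|N_1-N_3|^q}\preceq\delta$ by (\ref{slip}) and (\ref{gauss}). Using (\ref{path}) and interpolating between even $q$, we get
\begin{equation}
\|\widetilde N^{(z)}\rho^{s}-[N_2]\rho^{s-3/p}\|_{1/s}\preceq(1+|z|)^2\delta^s \label{cons}
\end{equation}
for fixed $0<s\le1/2$. In particular, $(\widetilde N^{(z)}-\widetilde N)/(1+|z|)^2$ is small.

Next, $\widetilde N\widetilde X-\widetilde{NX}$ is small for bounded $X$. Take a power of two $q$ and a dyadic number $s<1/q$. Then $(\widetilde N\widetilde X-\widetilde{NX})^{(z)}\rho^{1/q}$ equals
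\[
\int\! dt\,K(t)\,e^{it\cL}\Big\{\big(\widetilde N^{(z+it/\beta)}\rho^s[X]-\rho^s[NX]\big)\rho^{\frac1q-s-\frac1p}\Big\},
\]
where $K$ is the kernel of $e^{(s-z)\beta\cL}\hat f/\chi$. By (\ref{cons}), replacing $\widetilde N$ by the insertion $N_2$ costs $\preceq\delta^s$ in the $q$-norm. What remains is a path integral with insertion $(N_2-N)X$, whose norm is $\preceq\delta^{1/q}$. This proves tameness. Smallness follows by taking $q=2$ and $s\to1/2$. Taking adjoints gives the same result for $\widetilde X\widetilde N$.

Let $U_u=\widetilde X$ for $X=e^{2\pi iuN}$, so that $U_u=1$ at integer $u$. Writing $\simeq$ for equality up to small operators, we have shown
\[
[b,\xi]\simeq0,\qquad \partial_uU_u\simeq i(b-\xi)U_u\simeq iU_u(b-\xi)^{(z)} .
\]
The last error carries the factor $(1+|z|)^2$. Put $\Omega_y=\rho^{1/2+iy}$. For $|s|,|s'|\le p$, these relations show that the $u$ derivatives of
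\[
e^{iu\xi}e^{i(s-u)b}U_u\Omega_y\quad\text{and}\quad
U_{s+u}\Omega_ye^{i(s'-u)b}e^{iu\xi}
\]
have $2$-norm $\preceq(1+|y|)^2\delta^{1/2}$. Integrate the first from $0$ to $s$ and the second from $0$ to $s'$. If $s+s'$ is an integer, we obtain
\begin{equation}
\|e^{isb}\Omega_ye^{is'b}-e^{is\xi}\Omega_ye^{is'\xi}\|_2\preceq(1+|y|)^2\delta^{1/2}. \label{swap}
\end{equation}

Finally, consider the entire function
\[
\Phi(z)=\sum_kF_k\int_0^1ds\;e^{iskb}\,\Omega\,\big(e^{i(1-s)kb}\big)^{(z)},
\]
for which $\Phi(1/2)=B\Omega$. By (\ref{swap}), we may replace $b$ by $\xi$ in $\Phi(iy)\rho^{iy}$. The result is $\Omega_y$ multiplied by $\int_0^1ds\,F'(sx+(1-s)x')$, where $x$ and $x'$ are the spectral values of $\xi$ acting from the left and from the right. This factor is at most $C\sqrt p\,4^{-p}$ for $|x|,|x'|\le1$, and at most $C\sqrt p$ elsewhere. By (\ref{xi}), the latter region has weight at most $2^{1-p}$. Both contributions are below any power of $T$, so $\|\Phi(iy)\|_2\preceq(1+|y|)^2\delta^{1/2}$.

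On any line ${\rm Re}\,z=R$, tameness gives $\|\Phi\|_2\preceq1$. The three-lines theorem for $\Phi(z)/(1+z)^2$ yields $\|B\Omega\|_2\preceq\delta^{1/2-1/(4R)}$. Since $R$ is arbitrary, $B$ is small. This completes the proof of (\ref{main}).

Two limits provide checks. (a) For $V_0=0$ and $\gamma=-1$, Gaussian integration gives $m=1$, $\Gamma=\cosh^{-4}(s/2)$ and $\Xi=\Gamma\tanh^2(s/2)$, which solve (\ref{ode}). (b) At $g=1$ the charge $\kappa$ vanishes and the pinning argument gives no information. This is as it should be, since there is then a line of partially transmitting fixed points \cite{kf,mc}.

For the interactions studied by LEM, (\ref{main}) gives $G=O(T^{4-\epsilon})$ at $g=1/3$ and $G=O(T^{1-\epsilon})$ at $g=2/3$, now for every barrier height. For all $g<1/2$, it forces $c_1=0$ in (\ref{guin}). The proof also shows why. Oscillations within one well produce the $\omega^2$ term in the ac conductance \cite{guinea}, but they drop out of the dc current because the staircase is flat there. For a Josephson junction with shunt resistance $R<R_Q=h/4e^2$, the model (\ref{model}) applies with $g=R/R_Q$. Its linear dc resistance is thus $O(T^{2R_Q/R-2-\epsilon})$ for all nonzero Josephson and charging energies.

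In conclusion, we have proved that the dc conductance of a repulsive Luttinger liquid vanishes at least with the KF exponent, for any barrier height at finite bandwidth. We have not proved the matching lower bound, and the compactness argument does not locate the temperature at which (\ref{main}) sets in. The real-time step uses only thermal equilibrium, causality in the wire, and static bounds on the path. It should therefore be useful for other junctions where no exact solution is available.

\end{document}
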